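\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{ques}[thrm]{Question}
\newtheorem{exmple}[thrm]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\Cau}{\mathcal{C}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Res}{Res}

\title{Algebraic curves near laminations, entire curves and attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We construct algebraic curves inside prescribed open subsets of $\PP^N$. A minimal lamination with a transverse measure is a limit of algebraic curves, both as a current and in the Hausdorff metric. Every neighborhood of the closure of an entire curve contains an algebraic curve. Both statements were known in the plane, where curves are divisors. As an application, we show in every dimension that each neighborhood of an infinite attracting set of an endomorphism of $\PP^N$ contains an algebraic curve.
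\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a compact subset of the complex projective space $\PP^N$, $N\ge2$. If every neighborhood of $K$ contains an algebraic curve, then $K$ carries a non-zero closed positive current of bidimension $(1,1)$, obtained as a limit of normalized currents of integration. When $N=2$ the converse holds. Indeed, by the work of Duval--Sibony \cite{DS} and Guedj \cite{Gue}, a closed positive current of bidegree $(1,1)$ on projective space is a limit of rational divisors whose supports converge to its support. The proof relies on plurisubharmonic potentials and does not apply in higher codimension.

\begin{ques}\label{question}
Let $T\ne0$ be a closed positive current of bidimension $(1,1)$ on $\PP^N$. Does every neighborhood of $\Supp T$ contain an algebraic curve?
\end{ques}

This differs from the weak approximation problem studied in \cite{Dem,BH}. Weak convergence allows a small fraction of each curve to lie far from $\Supp T$, and so it does not produce a single curve in a given neighborhood.

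We answer Question \ref{question} in every dimension for the two classical sources of transcendental currents, minimal laminations and entire curves. We do not settle it for arbitrary currents. The first source was introduced by Ruelle and Sullivan (see \cite{Sul}).

\begin{defn}(see \cite{Ghy})
A \emph{lamination} is a compact metrizable space $M$ covered by flow boxes, each the product of a disc and a transversal, whose transition maps preserve the plaques and are holomorphic along them. It is \emph{minimal} if every leaf is dense. A \emph{transverse measure} is a non-zero, holonomy invariant family $\mu$ of Radon measures on the transversals. A map $f:M\to\PP^N$ is \emph{holomorphic} if it is continuous and holomorphic along the leaves. Integrating over the plaques and then against $\mu$ defines a closed positive current $T_{f,\mu}$ on $\PP^N$.
\end{defn}

\begin{thrm}\label{thm lamination}
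Let $M$ be a lamination with a transverse measure $\mu$ and let $f:M\to\PP^N$ be holomorphic and non-constant. Suppose that $M$ is minimal or, more generally, that the images of all leaves have the same Zariski closure. Then there are effective algebraic $1$-cycles $C_j$ and numbers $\lambda_j>0$ such that:
\begin{enumerate}
\item $\lambda_j[C_j]\to T_{f,\mu}$ as currents.
\item $\Supp C_j\to\Supp T_{f,\mu}$ in the Hausdorff metric.
\end{enumerate}
\end{thrm}

Many laminations admit such maps; see \cite{Ghy,Der}. Forn\ae ss, Sibony and Wold \cite{FSW} construct minimal laminations in projective space as limits of curves. Theorem \ref{thm lamination} goes in the opposite direction, and for solenoids it gives an exact criterion.

\begin{cor}\label{cor solenoid}
Let $M\subset\PP^N$ be a holomorphically embedded minimal lamination with totally disconnected transversals. Then $M$ is a Hausdorff limit of algebraic curves if and only if it has a transverse measure.
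\end{cor}

The second source is the Ahlfors construction, which attaches currents to an \emph{entire curve}, that is, a non-constant holomorphic map from $\CC$. Here we need no hypothesis on growth or recurrence.

\begin{thrm}\label{thm entire}
Let $K\subset\PP^N$ be a compact set containing an entire curve. Then every neighborhood of $K$ contains an algebraic curve.
\end{thrm}

\subsection{Attracting sets}
Let $\Phi$ be a non-constant holomorphic endomorphism of $\PP^N$. A \emph{trapping region} is a non-empty open set $U$ with $\Phi(\overline U)\subset U$, and $A=\bigcap_m\Phi^m(\overline U)$ is the associated \emph{attracting set}. Such a set need not be algebraic \cite{JW}. The planar case was studied by Forn\ae ss and Weickert \cite{FW}, who found entire curves in non-trivial attractors. In higher dimension Dinh \cite{Din} works with trapping regions that are assumed to contain a linear subspace, while the general theory of Taflin \cite{Taf} uses closed positive currents in place of subvarieties. To our knowledge it was open whether the trapping region of an infinite attracting set must contain any subvariety of positive dimension when $N\ge3$.

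\begin{thrm}\label{thm attractor}
Let $A$ be an attracting set of an endomorphism of $\PP^N$. Then either $A$ is finite or every neighborhood of $A$ contains an algebraic curve.
\end{thrm}

\subsection{An example}
The positivity of the ambient space cannot be dropped.

\begin{exmple}
Let $X\subset\PP^N$ be a simple abelian surface and let $K\subset X$ be a real subtorus of dimension $3$. It is foliated by parallel entire curves, and Haar measure gives a transverse measure. A small neighborhood of $K$ in $X$ is disjoint from one of its translates. It therefore contains no compact curve, since every curve on $X$ is ample. By Theorem \ref{thm lamination}, $K$ is nevertheless a Hausdorff limit of algebraic curves of $\PP^N$.
\end{exmple}

\subsection{Methods and related work}
In both proofs we build a closed surface with a nearly holomorphic map, and then correct the map in the uniform norm.

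For a lamination, the transverse measure solves a system of matching equations, and a nearby rational solution gives a closed surface. This device is familiar from \cite{KM,CGG}. Cattalani \cite{Cat} approximates closed positive currents by surfaces which are close to holomorphic on average. Our surface has genus comparable to its degree, so the linearized equation is in general obstructed. We avoid the obstruction by making a multivalued correction: a map $h$ to $\PP^1$ is replaced by the polynomial $(z-h)^k$, whose coefficients lie in a very positive line bundle.

For an entire curve, we cap off a large disc by a comparatively small non-holomorphic surface. Correcting the cap requires poles. In the gluing constructions of \cite{KMM,Don,Gou} the analogous freedom comes from attaching bubbles, which in our setting would leave the neighborhood. Instead we connect the cap to the interior of the disc itself. Uniform estimates for perturbations of non-degenerate Brody curves appear in \cite{MT}, and curves in small neighborhoods of projective varieties are studied in \cite{Voi}.

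\subsection{Outline of paper}
Section \ref{sec prelim} fixes notation and recalls a maximum principle. In Section \ref{sec lamination} we prove Theorem \ref{thm lamination} and Corollary \ref{cor solenoid}. Section \ref{sec charts} finds many flexible charts in an entire curve, and Section \ref{sec closing} uses them to prove Theorem \ref{thm entire}. Section \ref{sec attractor} treats attracting sets.

\section{Preliminaries}\label{sec prelim}

\subsection{Notation}
We use the following conventions:
\begin{itemize}
\item $d$ is the Fubini--Study distance, that is, the angle between lines. Thus $d([v+u],[v])\le 2t$ whenever $|u|\le t|v|$ and $t<1$;
\item $K_\delta$ is the closed $\delta$-neighborhood of $K$;
\item $\|f'\|$ is the norm of the derivative of a holomorphic map from a plane domain to $\PP^N$;
\item $\Cau g(z)=\frac1\pi\int\frac{g(a)}{z-a}\,dA(a)$ is the Cauchy transform. If $g$ is bounded with compact support, then $\Cau g$ is continuous and $\partial\,\Cau g/\partial\bar z=g$;
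\item $c$ and $C$ denote positive constants which may change from line to line.
\end{itemize}

Let $h:\Sigma\to\PP^N$ be a smooth map from a Riemann surface. The pulled-back connection makes $h^*\mathcal O(1)$ a Hermitian holomorphic line bundle with curvature $h^*\omega$, where $\omega$ is the curvature of $\mathcal O(1)$. The homogeneous coordinates give a tuple of sections $F=(F_0,\dots,F_N)$ with $h=[F]$, $|F|=1$ and $|\db F|\le C|\db h|$.

We use Brody's lemma \cite{Bro} in the following form. If the holomorphic maps from the unit disc to a compact set $K\subset\PP^N$ have unbounded derivative at the origin, then $K$ contains an entire curve with $\|f'\|\le1=\|f'(0)\|$.

\subsection{A maximum principle}
The next estimate is a standard one (compare \cite{Ber,MT}). We write $\nabla'$ for the $(1,0)$-part of the Chern connection.

\begin{lem}\label{lem max}
Let $E$ be a Hermitian holomorphic line bundle on a compact connected Riemann surface, with curvature form $\Theta\ge0$, $\Theta\not\equiv0$. Let $g$ be a smooth $E$-valued $(1,1)$-form with $|g|\le a\Theta$. Then there is a smooth section $s$ of $E$ with $\db\nabla's=g$ and $|s|\le2a$.
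\end{lem}

\begin{proof}
The operator $\db\nabla'$ is elliptic of index $0$. An element of its kernel satisfies $\nabla's=0$, so it defines a holomorphic section of the negative bundle $E^{*}$ and vanishes. Hence $s$ exists. Commuting the covariant derivatives gives
\[
i\partial\db|s|^2\ge |s|^2\,\Theta-2|s||g|\ge|s|(|s|-2a)\,\Theta .
\]
If $\max|s|>2a$, the strong maximum principle makes $|s|$ constant. This contradicts the inequality at a point where $\Theta>0$.
\end{proof}

\section{Closing a lamination}\label{sec lamination}

In this section we prove Theorem \ref{thm lamination}. We replace $M$ by the support of $\mu$, so that $\Supp T_{f,\mu}=f(M)$. Let $X$ be the common Zariski closure of the images of the leaves. It has positive dimension.

\subsection{Lifting to a product of lines}
Identify $\PP^N$ with the space of binary forms of degree $N$, and let $\varpi:(\PP^1)^N\to\PP^N$ send the roots to the form. We choose the identification so that two points of $X$ are coprime forms with simple roots. For each leaf $\mathcal L$, the normalization of $\mathcal L\times_{\PP^N}(\PP^1)^N$ is a branched cover of $\mathcal L$ of degree $N!$. We call it a \emph{lifted leaf}. It carries a holomorphic map $z=(z_1,\dots,z_N)$ to $(\PP^1)^N$.

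In a small flow box with leaf coordinate $w$, represent $f$ by a binary form $P$ whose coefficients are continuous and holomorphic in $w$. Put
\[
\Delta=\Disc(P)\,\Res(P,\partial_wP).
\]
The zero set $B\subset M$ of $\Delta$ is independent of the choices. Outside $B$ the roots are distinct and have non-zero derivatives. If $\Delta$ vanished on a plaque, then either all forms in $X$ would have a multiple root or they would all have a common root. Both cases are excluded.

Fix a leafwise metric, scaled so that every ball of radius $1$ in a leaf lies in a plaque of one of finitely many relatively compact flow boxes. Let $\beta$ be the leafwise distance to $B$, also viewed as a function on the lifted leaves. Hurwitz's theorem and the compactness of $M$ give two facts:
\begin{itemize}
\item There is a number $b$ such that every ball of radius $1$ in a leaf contains at most $b$ points of $B$.
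\item For each $\eta>0$, $|\Delta|$ is bounded below on $\{\beta\ge\eta/2\}$. Hence on this set the derivatives of the $z_i$ are bounded above and below, and the $z_i$ are injective on discs of a fixed radius.
\end{itemize}
For small $\eta$, the components of $\{\beta<2\eta\}$ in a leaf have diameter at most $4b\eta$. We fix $\eta$ so small that every connected subset of a lifted leaf whose projection has diameter at most $4(b+1)\eta$ lies over one plaque and is mapped by each $z_i$ into a hemisphere. This is possible by the continuity of roots.

\subsection{Faces and matching equations}
Fix a geodesic triangulation of $\PP^1$ and orient its edges. Take it so fine that each triangle lifts through $z_1$, at any point of $\{\beta\ge\eta\}$ above it, to a triangle of diameter less than $\eta/10$. Call a lifted edge \emph{good} if it is contained in $\{\beta\ge\eta\}$. A \emph{face} is a component of the complement of the good edges in a lifted leaf, completed along its boundary. A face is either a lifted triangle or lies over the closure of a component of $\{\beta<2\eta\}$. Consequently each face lies over one plaque, has boundedly many sides, and has an image of bounded area.

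Fix $t>0$ so small that $10t$ is less than the distance between any two disjoint cells of the triangulation, and that the inverse of $z_1$ along each good edge extends to the $20t$-neighborhood of its image, with values in $\{\beta\ge\eta/2\}$. On these neighborhoods $z_2,\dots,z_N$ are holomorphic functions of $z_1$ with derivatives bounded above and below.

Now let $\epsilon>0$. All constants in the rest of this section are independent of $\epsilon$. Partition the endpoints of good edges into finitely many Borel classes, so that two points of one class have the same image under $z_1$ and their functions $z_i$ differ by at most $\epsilon$ on the disc of radius $10t$. Partition the good edges in the same way into finitely many \emph{types}, using $10t$-neighborhoods. We require that the type of an edge also determine the classes of its endpoints.

The transverse measure induces finite measures on the set of good edges and on the set of faces, by counting along plaques. These are preserved by Borel bijections along leaves (see \cite[Chapter IV]{MS}). If $m$ denotes the measure on faces, then
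\begin{equation}\label{eq faces}
\int(\varpi\circ z)_*[\sigma]\,dm(\sigma)=N!\;T_{f,\mu}.
\end{equation}
Let $n_e^+(\sigma)$ and $n_e^-(\sigma)$ count the sides of $\sigma$ of type $e$ having $\sigma$ on the left and on the right respectively. Every good edge has one left and one right side, so
\begin{equation}\label{eq matching}
\int(n_e^+-n_e^-)\,dm=0\qquad\text{for every type }e.
\end{equation}

Partition the faces into finitely many Borel classes on which all $n_e^\pm$ are constant and the currents $z_*[\sigma]$ vary by at most $\epsilon$, in a norm inducing the weak topology on currents of bounded mass. Discard the null classes and choose one face in each remaining class. The masses of the classes form a positive solution of the system \eqref{eq matching}. As the system has integer coefficients, it has positive rational solutions arbitrarily close to this one. Choose one at $\ell^1$-distance at most $\epsilon$, multiply it by a common denominator $q$, and take the resulting number of copies of each chosen face.

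Pair the left and right sides of each type, and glue them by identifying points with the same value of $z_1$. We obtain a closed surface $\Sigma$, possibly disconnected, with $O(q)$ faces. The map $z_1:\Sigma\to\PP^1$ is a branched cover and gives $\Sigma$ a complex structure extending that of the faces. We equip $\Sigma$ with the pulled-back spherical metric. Let $\mathcal N_a$ and $\mathcal V_a$ be the $a$-neighborhoods of the glued edges and of their vertices. The ramification indices at the vertices are not controlled, but there is no other ramification in $\mathcal N_{5t}$.

All corners at a vertex of $\Sigma$ belong to the same class. For $i\ge2$, use the function $z_i$ of one representative of that class near the vertex, use the functions $z_i$ of the faces elsewhere, and interpolate by a partition of unity. This gives smooth maps $h_i:\Sigma\to\PP^1$ such that, for small $\epsilon$:
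\begin{enumerate}
\item[(a)] $h_i$ is holomorphic outside $\mathcal N_{2t}\setminus\mathcal V_t$, and $|\db h_i|\le C\epsilon$.
\item[(b)] On $\mathcal N_{4t}\setminus\mathcal V_{t/4}$ the derivatives of $h_i$ of each order are bounded, and $h_i^*\omega\ge c\,z_1^*\omega$.
\end{enumerate}
On each face, the map $h=(z_1,h_2,\dots,h_N)$ differs from $z$ only near the boundary, and by $O(\epsilon)$ in the $C^1$ norm. By \eqref{eq faces},
\begin{equation}\label{eq approx}
q^{-1}(\varpi\circ h)_*[\Sigma]\longrightarrow N!\;T_{f,\mu}\qquad(\epsilon\to0).
\end{equation}
Moreover $h$ has energy $O(q)$, and $\varpi(h(\Sigma))$ lies within $O(\epsilon)$ of $f(M)$.

\subsection{The multivalued correction}

\begin{prop}\label{prop multi}
There is an integer $k$, independent of $\epsilon$, with the following property. For small $\epsilon$ and each $i\ge2$, there is an effective divisor $\Gamma_i\subset\Sigma\times\PP^1$, finite of degree $k$ over $\Sigma$, such that
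\[
\sup_{(x,y)\in\Gamma_i}d(y,h_i(x))\longrightarrow0\qquad(\epsilon\to0).
\]
\end{prop}

\begin{proof}
We first construct a metric on $T_\Sigma$. On each face, the vector field $\Delta\,\partial/\partial w$ lifts to a holomorphic vector field $\xi$, since $\Delta$ vanishes at the branch points. Near a vertex, let $\xi$ be the lift of $\zeta\,\partial/\partial\zeta$, where $\zeta$ is an affine coordinate on $\PP^1$ centered at the image of the vertex. The norms of these fields are bounded above and below on $\mathcal N_{4t}\setminus\mathcal N_{3t}$ and on $\mathcal V_{t/2}\setminus\mathcal V_{t/4}$ respectively.

Use the metric $|\xi|=1$ on $\Sigma\setminus\mathcal N_{4t}$ and on $\mathcal V_{t/4}$, use the spherical metric on $\mathcal N_{3t}\setminus\mathcal V_{t/2}$, and interpolate. Near a zero of $\xi$ the weight of this metric is the logarithm of the squared modulus of a holomorphic function. We replace it by its regularized maximum with a very negative constant. The result is a smooth metric whose curvature is bounded on $\mathcal N_{4t}\setminus\mathcal V_{t/4}$ and non-negative elsewhere.

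Put $H=h_i^*\mathcal O(k)$ and $E=H\otimes T_\Sigma$. By (a) and (b), for a fixed large $k$ the curvature of $E$ is non-negative on $\Sigma$ and at least $z_1^*\omega$ on $\mathcal N_{4t}\setminus\mathcal V_{t/4}$. Write $h_i=[F_0:F_1]$ and consider the binary form
\[
G=(F_1Y_0-F_0Y_1)^k
\]
with coefficients in $H$. If $\gamma$ is one of its coefficients, then $g=\db\gamma$ is an $E$-valued $(1,1)$-form of size $O(\epsilon)$ supported in the closure of $\mathcal N_{2t}\setminus\mathcal V_t$. Lemma \ref{lem max}, applied to each component of $\Sigma$, gives $s$ with $\db\nabla's=g$ and $|s|\le C\epsilon$.

The form $u=\nabla's$ is a section of $H$ with $\db u=\db\gamma$. Interior gradient estimates give $|u|\le C\epsilon$ on $\mathcal N_{3t}\setminus\mathcal V_{t/2}$. On each component of the complement, $u$ and $h_i$ are holomorphic and $h_i$ takes values in a hemisphere. There $H$ has a holomorphic frame with norm bounded above and below, so the maximum principle gives $|u|\le C\epsilon$ on all of $\Sigma$.

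Replacing each $\gamma$ by $\gamma-u$, we obtain a binary form with holomorphic coefficients which is uniformly within $O(\epsilon)$ of $G$. Its zero divisor has the required property by the continuity of roots.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm lamination}]
The fiber product $\Gamma_2\times_\Sigma\dots\times_\Sigma\Gamma_N$ is finite and flat of degree $k^{N-1}$ over $\Sigma$. Let $\Gamma$ be the disjoint union of the normalizations of its components, repeated according to multiplicity. Together with $z_1$, the projections define a holomorphic map $a:\Gamma\to(\PP^1)^N$ which is non-constant on every component. Let $a'$ be the pullback of $h$ to $\Gamma$. By Proposition \ref{prop multi}, $\sup d(a,a')\to0$.

The two maps are joined by a geodesic homotopy. Holomorphic maps minimize energy in their homotopy class, so both have energy $O(q)$. For a smooth $2$-form $\alpha$, Stokes' theorem applied to the homotopy gives
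\[
\Big|\int_\Gamma a^*\alpha-\int_\Gamma a'^*\alpha\Big|\le C\sup|d\alpha|\,\sup d(a,a')\int_\Gamma\big(|da|^2+|da'|^2\big)=o(q).
\]
The cycle $C_\epsilon=(\varpi\circ a)_*[\Gamma]$ is algebraic by Chow's theorem, and \eqref{eq approx} shows that $[C_\epsilon]/(qk^{N-1}N!)\to T_{f,\mu}$. Its support lies within $o(1)$ of $f(M)$. Conversely, by weak convergence every open set meeting $f(M)$ meets $\Supp C_\epsilon$ for small $\epsilon$. This proves the Hausdorff convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor solenoid}]
A transverse measure on a minimal lamination has full support, so one implication is Theorem \ref{thm lamination}.

Conversely, a Hausdorff limit of curves carries a closed positive current $T$ of mass $1$. Locally $M$ is a disjoint union of holomorphic graphs over a disc, indexed by a compact totally disconnected set. For a clopen set $\tau$ of indices, the restriction $T_\tau$ of $T$ to the corresponding graphs is closed. Its pushforward to the disc is therefore a constant $\mu(\tau)$, and these constants define a measure. Since the support of $T_\tau$ is bounded in the vertical direction, its mass is locally $O(\mu(\tau))$. By the support theorem, $T_\tau/\mu(\tau)$ tends to the current of a graph when $\tau$ shrinks to a point through sets of positive measure. Refining clopen partitions, we find that $T$ is the integral of the graphs against $\mu$. As $T$ determines $\mu$, these local measures are holonomy invariant.
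\end{proof}

\section{Flexible charts in an entire curve}\label{sec charts}

We now begin the proof of Theorem \ref{thm entire}. By Brody's lemma and Montel's theorem, the property of containing an entire curve passes to the intersection of a chain of compact sets. By Zorn's lemma we may assume that $K$ is minimal with this property. Then \emph{every entire curve in $K$ is dense in $K$}.

Fix $0<\delta<1/10$. We must find an algebraic curve in $K_{5\delta}$, so we may assume that \emph{$K_{5\delta}$ contains no rational curve}.

\subsection{A disc with many charts and a short boundary}
Let $f$ be an entire curve in $K$. After composing with the exponential we may suppose that $f$ is periodic. Define its local scale by
\[
r(z)=\sup\{s>0:\ \|f'\|\le1/s\text{ on the disc }D(z,s)\}.
\]
This function is positive, finite and $1$-Lipschitz. Let $\nu(R)$ be the maximum, over all $s>0$, of the cardinality of an $s$-separated subset of $\{|z|\le R,\ r(z)\le s\}$. The function $\nu$ is finite and non-decreasing, and it tends to infinity by periodicity. The set $\{|z|\le R,\ r\le s\}$ has area at most $\pi s^2\nu(R)$, so
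\begin{equation}\label{eq area}
\int_{|z|\le R}\frac{dA}{r}\le\int_0^\infty\pi\min\big(R^2,\nu(R)t^{-2}\big)\,dt=2\pi R\sqrt{\nu(R)}.
\end{equation}

There are arbitrarily large $R$ with $\nu\big(R+R\,\nu(R)^{-0.1}\big)\le2\nu(R)$. Otherwise, iterating the opposite inequality would make $\nu$ unbounded on a bounded interval. We let $R$ tend to infinity through such values and write
\[
\nu=\nu(R),\qquad n=\nu^{0.01}.
\]
From now on constants are independent of $R$, and $o(1)$ refers to the limit $R\to\infty$ with all other parameters fixed.

\begin{prop}\label{prop charts}
After passing to a subsequence of radii, there is an entire curve $f_*$ in $K$ with $\|f_*'\|\le2$ for which the following holds. For each $R$ there are a closed disc $D$ centered at $0$ and at least $\nu^{0.9}$ disjoint discs $D_\tau\subset D$, with affine coordinates $z_\tau$ satisfying $\{|z_\tau|\le n/4\}\subset D_\tau$, such that:
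\begin{enumerate}
\item $D$ has radius at least $R$, and $\int_{\partial D}|dz|/r\le C\nu^{0.6}$.
\item In the coordinate $z_\tau$, the map $f$ converges to $f_*$ on compact sets, uniformly in $\tau$.
\item For every $x\in\CC$ we have $\sum_{\tau:\,x\notin D_\tau}|z_\tau(x)|^{-3}\le Cn^{-3}$.
\item If $x\in D_\tau$ and $p$ is not in the interior of $D$, then $|x-p|\ge r(p)/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\theta=\nu^{-0.1}$. By \eqref{eq area}, some circle of radius between $R(1+\theta/2)$ and $R(1+\theta)$ satisfies (1).

Let $s$ realize the maximum defining $\nu$. Comparing areas gives $s\le4R\nu^{-1/2}$. From the corresponding set extract a $10ns$-separated subset with at least $c\nu/n^2$ points. For each of its points $w_0$, there is $w_1\in D(w_0,2s)$ with $\|f'(w_1)\|\ge1/(2s)$. As in Zalcman's lemma \cite{Zal}, let $w_\tau$ maximize $(ns-|w-w_1|)\|f'(w)\|$ on $D(w_1,ns)$. Put
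\[
z_\tau=\|f'(w_\tau)\|\,(z-w_\tau),\qquad D_\tau=D(w_\tau,ns).
\]
The maximum is at least $n/2$. Hence $\|f'(w_\tau)\|\ge1/(2s)$, and in the coordinate $z_\tau$ the derivative of $f$ has norm $1$ at the origin and at most $2$ on $\{|z_\tau|\le n/4\}$.

The points $w_\tau$ are $6ns$-separated, which gives (3). In the situation of (4) we have $r(x)\le4ns$ and $|x-p|\ge R\theta/4\ge4ns$ for large $R$. Thus $r(p)\le|x-p|+r(x)\le2|x-p|$.

Finally, by the Arzel\`a--Ascoli theorem, for each integer $m$ the rescaled maps fall into boundedly many classes of diameter $1/m$ on $\{|z_\tau|\le m\}$. There are at least $c\nu^{0.98}$ charts, so a diagonal argument retains $\nu^{0.9}$ of them satisfying (2).
\end{proof}

\subsection{Perturbing the model curve}
Write $f_*=[F_*]$, where $F_*:\CC\to\CC^{N+1}\setminus\{0\}$ is holomorphic. For an entire function $\sigma$ put $\|\sigma\|=\sup|\sigma|/|F_*|$. If $\ell$ is a unit linear form with $\ell(F_*(a))=0$, then the bound on $\|f'_*\|$ gives
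\begin{equation}\label{eq division}
\Big|\frac{\ell(F_*(z))}{z-a}\Big|\le\frac{3\,|F_*(z)|}{1+|z-a|}.
\end{equation}

The map $f_*$ is not rational, since $K$ contains no rational curve. For each $m$, the forms $\ell$ such that $\ell(F_*)$ vanishes identically or has at most $m$ zeros form a closed set, by Hurwitz's theorem. This set has empty interior, since otherwise Picard's theorem would make all ratios of coordinates of $F_*$ rational. By Baire's theorem we can choose unitary coordinates in which each component $F_{*i}$ is non-zero and has infinitely many zeros.

For $j\ge1$, let $V_j$ be the space of entire functions of the form $\sum_iR_iF_{*i}$, where the $R_i$ are rational functions that are $O(|z|^{-j})$ at infinity.

\begin{lem}\label{lem decay}
The space $V_{j+1}$ is dense in $V_j$.
\end{lem}

\begin{proof}
It suffices to find, for each $i$, entire functions $QF_{*i}$ of arbitrarily small norm, where $Q$ is rational and $Q=z^{-j}+O(|z|^{-j-1})$. Choose $mj$ zeros of $F_{*i}$ with mutual distances at least $2m$, and divide them into $m$ groups of size $j$. For each group form $F_{*i}/\prod(z-a)$, the product being taken over the group. By \eqref{eq division} this function has norm at most $3$, and it is at most $|F_*|/m$ at distance at least $m$ from the group. The average of these $m$ functions has norm at most $4/m$.
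\end{proof}

Let $W$ be the set of points of the form
\[
[F_*(a)+\sigma(a)v],\qquad a\in\CC,\quad \sigma\in V_7,\quad \sigma(a)\ne0,\quad v\in\CC^{N+1},\quad \|\sigma\|\,|v|<\delta .
\]
For fixed $(a,\sigma)$ these points form an open set. Thus $W$ is an open subset of $K_{2\delta}$.

\begin{prop}\label{prop range}
We have $K\subset W$.
\end{prop}

\begin{proof}
Let $y\in K$. By Lemma \ref{lem decay}, it is enough to represent $y$ as above with $\sigma\in V_1$. In a unitary frame in which $y=[1:0]$, write $F_*=(G,Gw)$ with $w$ meromorphic and $\CC^N$-valued. Here $G\not\equiv0$ because $f_*$ is dense in $K$. Put $\delta_1=\delta^2/4$.

Suppose first that $|w|\le\delta_1$ on the circle $|z|=m$ for infinitely many integers $m$. Since $w$ is not constant, one of these circles encloses a pole. Let $w^-$ be the sum of the principal parts of $w$ inside that circle, and let $b=|w^-(a)|$ be the maximum of $|w^-|$ on it. By the maximum principle,
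\[
|w-w^-|\le b+\delta_1\ \text{ inside the circle},\qquad |w^-|\le b\ \text{ outside}.
\]
If $b\le\delta$, the rational curve $[1:w^-]$ lies in $K_{4\delta}$, which is excluded. So $b>\delta$. The function $\sigma=G\,\langle w^-,w^-(a)/b\rangle$ belongs to $V_1$, and satisfies $\|\sigma\|\le2+b$ and $\sigma(a)=bG(a)$. For $v=(0,-w(a)/b)$ we have $[F_*(a)+\sigma(a)v]=y$ and $\|\sigma\||v|\le3\delta_1/\delta<\delta$.

In the remaining case, for every large integer $m$ there is a point $a_m$ with $|a_m|=m$ and $d(f_*(a_m),y)\ge\delta_1/2$. By density, for any $\epsilon<\delta_1/4$ we can choose $a$ with $d(f_*(a),y)\le\epsilon$. There are unit linear forms $\ell_m$ with
\[
\ell_m(F_*(a_m))=0,\qquad|\ell_m(F_*(a))|\ge\delta_1|F_*(a)|/8 .
\]
Choose an interval $I$ of large integers $m>|a|$ such that $1\le\sum_I(m\log m)^{-1}\le2$, and set
\[
\sigma(z)=\sum_{m\in I}\frac{e^{i\theta_m}}{\log m}\,\frac{\ell_m(F_*(z))}{z-a_m}\in V_1 .
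\]
For suitable phases $\theta_m$ we have $|\sigma(a)|\ge\delta_1|F_*(a)|/16$. By \eqref{eq division}, at a point with $|z|=t$,
\[
\frac{|\sigma(z)|}{|F_*(z)|}\le\sum_{m\in I}\frac{3}{(1+|t-m|)\log m}.
\]
The terms with $|t-m|\ge m/2$ contribute at most $12$. The others have $2t/3<m<2t$, so their sum is also bounded by an absolute constant. Thus $\|\sigma\|\le C$ with $C$ independent of $\epsilon$. We can now reach $y$ with $\|\sigma\||v|\le16C\epsilon/\delta_1$, which is less than $\delta$ for small $\epsilon$.
\end{proof}

\section{Closing an entire curve}\label{sec closing}

We keep the notation of Section \ref{sec charts}.

\subsection{Capping off the disc}
Using a Whitney partition of unity, choose a smooth function $\tilde r$ comparable to $r$ with $|\nabla^j\tilde r|\le C_jr^{1-j}$ for all $j$. We say that a family of metrics has \emph{bounded geometry} if the injectivity radius is uniformly bounded below and the curvature and each of its derivatives are uniformly bounded.

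\begin{lem}\label{lem cap}
There is a compact set $Y\subset W$ with the following property. For large $R$, the disc $D$ embeds in a closed connected oriented Riemannian surface $S$ carrying a smooth map $h:S\to Y$ such that, uniformly in $R$:
\begin{enumerate}
\item $S$ has bounded geometry and $|dh|\le C$.
\item $S\setminus D$ has area at most $C\nu^{0.6}$.
\item The $c$-neighborhood $D^+$ of $D$ is an open subset of $\CC$ on which $h=f$ and the metric is $|dz|^2/\tilde r^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The metric $|dz|^2/\tilde r^2$ has bounded geometry, and $f$ is uniformly Lipschitz for it. On $\partial D$ the function $r$ is at most twice the radius of $D$. Hence $\partial D$ has a collar of fixed width, its geodesic curvature and the derivatives of the latter are bounded, and its length $\lambda$ satisfies $c\le\lambda\le C\nu^{0.6}$. In the outer part of the collar, deform the metric to a product and reparametrize $f$ so that it is independent of the normal coordinate.

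Fix a finite complex $Y_0\subset W$ which is a neighborhood of $K$ and a subcomplex of a smooth triangulation of $\PP^N$. Simplicial approximation gives a uniformly Lipschitz homotopy, on a cylinder of unit height, from the boundary loop to an edge loop with $O(\lambda)$ edges. We replace each degenerate edge by an edge followed by its reverse. The loop is homologous to zero in $Y_0$, since it bounds $f|_D$. The group of simplicial $1$-boundaries is free, so the boundary map onto it has a linear section. The loop therefore bounds an integral chain with $O(\lambda)$ triangles. Pairing the edges of these triangles and of the loop according to their cancellation gives an oriented surface which closes up the cylinder. We keep the component containing the cylinder.

It remains to bound the valences. Compose with a Lipschitz self-map of $Y_0$ which preserves each simplex and collapses a neighborhood of each vertex. One more cylinder absorbs the linear homotopy to the identity. Cutting off the corners at a vertex of valence $m$ now leaves a polygonal hole with $O(m)$ sides, on whose boundary the map is constant. Fill it with a polygon triangulated in a zigzag, and extend the map by the same constant. The resulting triangulation has bounded valence and $O(\lambda)$ triangles. Give it the equilateral metric, smooth the cone points using finitely many local models, and join it to the flat cylinder. Finally, smooth the map at a small fixed scale outside $D^+$. Its values stay in a fixed compact subset $Y$ of $W$.
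\end{proof}

\subsection{Solving $\db$ with poles}
Give $S$ the complex structure of its metric and multiply all lengths by $n$. Let $\mathcal P$ be a maximal $20$-separated subset of the closure of $S\setminus D$. Then
\begin{equation}\label{eq count}
\#\mathcal P\le C\nu^{0.62}.
\end{equation}
By bounded geometry, the ball of radius $1000$ about $p\in\mathcal P$ has a holomorphic coordinate $\zeta_p$, centered at $p$, in which the metric is $(1+o(1))|d\zeta_p|^2$. Call $p$ \emph{inner} if it is within distance $200$ of $D$. For inner points we take $\zeta_p=n(z-p)/\tilde r(p)$, which is defined on all of $D^+$.

Let $\kappa:S\to S$ be a smooth map with bounded derivative which preserves each disc $\{|\zeta_p|\le5\}$, collapses $\{|\zeta_p|\le4\}$ to $p$, and is the identity elsewhere. Let $L=(h\circ\kappa)^*\mathcal O(1)$, with its tuple of sections $F$. Define $Z$ to be the closed $6$-neighborhood of $S\setminus D$ with the discs $\{|\zeta_p|<2\}$ removed. Then $\db F$ is supported in $Z$ and has size $O(1/n)$. By Proposition \ref{prop charts}(4), $Z$ is disjoint from the discs $D_\tau$.

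Choose a cutoff function $\chi$ which equals $1$ within distance $400$ of $D$ and vanishes beyond distance $500$. For inner $p$ put $\chi_p=\chi$. For the other $p$, let $\chi_p$ equal $1$ on $\{|\zeta_p|\le60\}$ and vanish outside $\{|\zeta_p|\le100\}$. We take these functions to have bounded derivatives and, by composing with $\kappa$, to be constant on every disc $\{|\zeta_{p'}|\le4\}$.

\begin{lem}\label{lem poles}
There is an integer $l$ with the following property. For large $R$ there is a linear operator $Q$, from bounded $L$-valued $(0,1)$-forms on $Z$ to continuous sections of $L$ over $S\setminus\mathcal P$, such that if $\sup|g|\le1$ then:
\begin{enumerate}
\item On $S\setminus\mathcal P$, the form $\db Qg-g$ is supported in $Z$ and has size at most $1/4$.
\item $Qg$ has a pole of order at most $l$ at each $p$, and $|Qg|\le C$ outside the discs $\{|\zeta_p|<2\}$.
\item $|Qg|=o(1)$ on the discs $D_\tau$, uniformly in $g$ and $\tau$.
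\end{enumerate}
\end{lem}

\begin{proof}
Partition $Z$ into Borel sets $Z_p\subset\{2\le|\zeta_p|\le30\}$. Choose a unit linear form $\ell_p$ such that $e_p=\ell_p(F)$ has norm $1$ at $p$. Then $|e_p|\le1$ everywhere and $|e_p|\ge1/2$ on $Z_p$. Using the Cauchy transform in the coordinate $\zeta_p$, set
\[
Qg=\sum_p\chi_p\,e_p\,\varphi_p,\qquad \varphi_p=\zeta_p^{-l}\;\Cau\big(\zeta_p^{\,l}\,1_{Z_p}\,g/e_p\big).
\]
We have $|\varphi_p|\le C(30/|\zeta_p|)^l$ with $C$ independent of $l$.

Fix $x\in S$ and consider the points $p$ with $x\in\Supp\chi_p$. For $1\le t\le cn$, only $O(t^2)$ of them satisfy $|\zeta_p(x)|\le t$. For inner points this holds because $r(p)$ is then comparable to $r(x)$. If $l\ge100$, then \eqref{eq count} shows that the points with $|\zeta_p(x)|\ge cn$ contribute
\[
O(\nu^{0.62}n^{-l})=o(1)
\]
to $\sum|\varphi_p(x)|$. This proves (2). It also proves (3), since on $D_\tau$ only inner points contribute, and they satisfy $|\zeta_p|\ge cn$ by Proposition \ref{prop charts}(4). Finally,
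\[
\db Qg-g=\sum_p\varphi_p\,e_p\,\db\chi_p+\sum_p\chi_p\,\varphi_p\,\ell_p(\db F).
\]
Both sums are supported in $Z$, and the second is $o(1)$. Since $|\zeta_p|\ge60$ on the support of $\db\chi_p$, the first is at most $C2^{-l}+o(1)$ with $C$ independent of $l$. A large $l$ gives (1).
\end{proof}

We fix $l$ from now on.

\subsection{Replacing the poles by handles}
We introduce an integer $k>l$ and a large number $\rho$. We will first choose $k$, then $\rho$, and then $R$. Constants are independent of $k$ and $\rho$, except that those in $O_k(\cdot)$ may depend on $k$.

Since $h(p)\in Y\subset W$, for each $p\in\mathcal P$ there are $a_p\in\CC$, $\sigma_p\in V_7$ and $v_p\in\CC^{N+1}$ such that
\[
\sigma_p(a_p)=1,\qquad\|\sigma_p\|\,|v_p|<\delta,\qquad [F^p(a_p)]=h(p),\quad\text{where } F^p=F_*+\sigma_pv_p .
\]
By the compactness of $Y$, the pairs $(a_p,\sigma_p)$ can be taken from a finite list independent of $R$. In particular $|F^p-F_*|\le C(1+|z|)^{-7}|F_*|$. Define
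\[
\pi_p=a_p+\frac1{\zeta_p^k-1},\qquad G_p=\{|\zeta_p|<3,\ |\pi_p|<2\rho\}.
\]
For large $\rho$, the set $\{\rho<|\pi_p|<2\rho\}$ consists of $k$ annuli around the $k$-th roots of unity, and $\pi_p$ is injective on each.

Assign a different chart $\tau$ to each of these annuli, for all $p$. By \eqref{eq count} and Proposition \ref{prop charts} there are enough charts when $R$ is large, and we leave at least one unused. Below, $\tau$ ranges over the charts that are used. Let $S^\circ$ be the complement in $S$ of the discs $\{|\zeta_p|\le2\}$ and $\{|z_\tau|\le\rho\}$. Glue each $G_p$ to $S^\circ$ in two ways:
\begin{itemize}
\item along the \emph{ring} $\{2<|\zeta_p|<3\}$, by the identity;
\item along each of its $k$ annuli, to the corresponding $A_\tau=\{\rho<|z_\tau|<2\rho\}$, by $z_\tau=\pi_p$.
\end{itemize}
The result is a compact connected Riemann surface $\Sigma$.

On $\{|\zeta_p|<4\}$, trivialize $L$ so that $F$ is the constant $F^p(a_p)$. On $\{|z_\tau|\le2\rho\}$, trivialize $L$ holomorphically so that $F=F_*+o(1)$. To see that this is possible, project $F_*$ orthogonally onto the line $f$ over a slightly larger disc. By Proposition \ref{prop charts}(2), this gives a smooth lift $F'$ of $f$ with $F'=F_*+o(1)$ and $\db F'=\alpha F'$, where $\alpha=o(1)$. Then $e^{-\Cau\alpha}F'$ is the required holomorphic lift. Using these trivializations, glue $L|_{S^\circ}$ to the trivial bundles on the $G_p$. We obtain a holomorphic line bundle $\tilde L$ on $\Sigma$.

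Let $\{1-\psi,\psi\}$ be a partition of unity subordinate to the cover of $\Sigma$ by $S^\circ$ and $\bigcup G_p$, with $|d\psi|\le C$ on the rings and $|d\psi|\le C/\rho$ on the $A_\tau$. Here and below, forms on $A_\tau$ are measured in the coordinate $z_\tau$. For a section $u$ on $S^\circ$ and functions $u_p$ on $G_p$, put $u\#u_p=(1-\psi)u+\psi u_p$. Then
\begin{equation}\label{eq glue}
\db(u\#u_p)=(1-\psi)\,\db u+\psi\,\db u_p+(u_p-u)\,\db\psi .
\end{equation}

Our approximate solution is $\tilde F=F\#(F^p\circ\pi_p)$. The relative difference between its two terms is $O(2^{-k})$ on the rings and $O(\rho^{-7})+o(1)$ on the $A_\tau$. So for large parameters $\tilde F$ has no zeros and $[\tilde F]$ takes values in $K_{3\delta}$. All pointwise sizes of sections below are taken relative to $|\tilde F|$, which is comparable to $|F_*\circ\pi_p|$ on $G_p$.

Let $\mathcal E$ be the Banach space of bounded $\tilde L$-valued $(0,1)$-forms which vanish outside $Z\cup\bigcup A_\tau$, with the norm
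\[
\|g\|_{\mathcal E}=\sup_Z|g|+\rho^5\sup_\tau\sup_{A_\tau}|g| .
\]
By \eqref{eq glue}, the components of $\db\tilde F$ belong to $\mathcal E$, and
\begin{equation}\label{eq error}
\|\db\tilde F\|_{\mathcal E}\le C2^{-k}+C\rho^{-3}+o(1).
\end{equation}

\begin{prop}\label{prop inverse}
There is a constant $C$ such that, if $k$, $\rho$ and $R$ are successively chosen large enough, every $g\in\mathcal E$ has the form $\db u$ for a continuous section $u$ of $\tilde L$ with $\sup|u|\le C\|g\|_{\mathcal E}$.
\end{prop}

\begin{proof}
By a Neumann series, it suffices to construct a linear operator $\tilde Q$ with
\[
\sup|\tilde Qg|\le C\|g\|_{\mathcal E},\qquad\|\db\tilde Qg-g\|_{\mathcal E}\le\tfrac12\|g\|_{\mathcal E}.
\]
We use the multipliers
\[
m_p=\frac{\zeta_p^k}{\zeta_p^k-1}\;\sigma_p\circ\pi_p ,
\]
which equal $1+O(2^{-k})$ on the rings. Suppose that $u$ is holomorphic on $\{0<|\zeta_p|<2\}$, has a pole of order at most $l$ at $p$, and has size at most $1$ on the boundary circle. Then $\zeta_p^lu$ is bounded by the maximum principle. We also have $|\zeta_p^{k-l}/(\zeta_p^k-1)|\le1+|\pi_p-a_p|$. Since $\sigma_p\in V_7$, the product $m_pu$ is holomorphic on $G_p\cap\{|\zeta_p|<2\}$ and has size
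\begin{equation}\label{eq multiplier}
|m_pu|\le C(1+|\pi_p|)^{-6}.
\end{equation}
We treat the two parts of $\mathcal E$ separately, assuming $\|g\|_{\mathcal E}\le1$.

\medskip
\noindent\emph{Forms supported in $Z$.}
Put $u=Qg$ and $\tilde Qg=u\#(m_pu)$. This section is bounded, by Lemma \ref{lem poles}(2) and \eqref{eq multiplier}. By \eqref{eq glue}, the error $\db\tilde Qg-g$ is at most $1/4+O(2^{-k})$ on $Z$. On $A_\tau$ it is $O(\rho^{-7})+o(1)$, by \eqref{eq multiplier} and Lemma \ref{lem poles}(3). It vanishes elsewhere, so its norm is at most $1/2$ for large parameters.

\medskip
\noindent\emph{Forms supported in the annuli.}
On $A_\tau$ write $g=\sum_ig_{\tau i}F_{*i}$, where $g_{\tau i}=g\,\overline{F_{*i}}/|F_*|^2=O(\rho^{-5})$. Fix quadratic polynomials $q_i$ whose roots are two distinct zeros of $F_{*i}$. In the coordinate $z=z_\tau$, set
\[
R_{\tau i}=q_i^{-1}\,\Cau(q_i\,g_{\tau i}),\qquad y_\tau=\sum_iR_{\tau i}F_{*i}.
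\]
The function $y_\tau$ has no poles and satisfies $\db y_\tau=1_{A_\tau}g$. The Cauchy transforms are $O\big(\rho^{-1}(\rho+|z|)^{-1}\big)$. Hence, for large $\rho$,
\begin{equation}\label{eq tails}
\frac{|y_\tau|}{|F_*|}\le C\rho^{-2}(1+|z|)^{-2},\qquad\qquad |R_{\tau i}|\le C|z|^{-3}\quad\text{for }|z|\ge\rho .
\end{equation}

On $S\setminus\bigcup\{|z_\tau|\le\rho\}$ define
\[
u=\chi\sum_{\tau,i}R_{\tau i}(z_\tau)\,F_i .
\]
By \eqref{eq tails} and Proposition \ref{prop charts}(3), this section has the following properties:
\begin{itemize}
\item It is bounded, and holomorphic outside $Z\cup\bigcup A_\tau$.
\item On $Z$ and on the discs $\{|\zeta_p|\le2\}$, both $u$ and $\db u$ are $o(1)$.
\item On $A_\tau$ we have $u=y_\tau+o(1)$ and $\db u=g+o(1)$.
\end{itemize}

If $\tau$ is attached to $G_p$, let $\Lambda_\tau(\zeta_p)$ be the polynomial of degree $k-1$ which equals $1$ at the $k$-th root of unity assigned to $\tau$ and vanishes at the others. Put
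\[
u_p=m_pu+\sum_{\tau\text{ attached to }G_p}\Lambda_\tau\cdot(y_\tau\circ\pi_p),\qquad\tilde Qg=u\#u_p .
\]
By \eqref{eq multiplier} and \eqref{eq tails}, $u_p$ has size $O_k(\rho^{-2})+o(1)$ on $G_p$. Thus $\tilde Qg$ is bounded, and the error on $Z$ is $O_k(\rho^{-2})+o(1)$.

On $A_\tau$ we have $\Lambda_\tau=1+O_k(\rho^{-1})$, while the other $\Lambda_{\tau'}$ in the sum are $O_k(\rho^{-1})$. There each $y_{\tau'}\circ\pi_p$ has size $O(\rho^{-4})$, and its $\db$ has size $O(\rho^{-5})$. Consequently, on $A_\tau$,
\[
u_p-u=O_k(\rho^{-5})+o(1),\qquad\db u_p=g+O_k(\rho^{-6}).
\]
By \eqref{eq glue}, the error on $A_\tau$ is $O_k(\rho^{-6})+o(1)$. There is no error elsewhere, so $\|\db\tilde Qg-g\|_{\mathcal E}=O_k(\rho^{-1})+o(1)$. This is at most $1/2$ for large parameters.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm entire}]
Apply Proposition \ref{prop inverse} to the components of $\db\tilde F$. By \eqref{eq error}, for any $\epsilon>0$ we can choose the parameters so that $\tilde F-u$ is holomorphic for a tuple $u$ with $|u|\le\epsilon|\tilde F|$. For $\epsilon\le\delta$ this defines a holomorphic map $\Sigma\to K_{5\delta}$.

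On the unit disc of an unused chart, this map is within $2\epsilon+o(1)$ of the non-constant map $f_*$. It is therefore non-constant when $\epsilon$ is small and $R$ is large. By Chow's theorem its image is an algebraic curve.
\end{proof}

\section{Attracting sets}\label{sec attractor}

\begin{proof}[Proof of Theorem \ref{thm attractor}]
Let $U$ be a trapping region for $A$. The compact sets $\Phi^m(\overline U)$ decrease to $A$, and $\Phi(A)=A$.

Suppose first that $\overline U$ contains an entire curve. Since $\Phi$ is finite, so does each $\Phi^m(\overline U)$. An open neighborhood of $A$ contains one of these compact sets, and hence contains an algebraic curve by Theorem \ref{thm entire}.

Otherwise Brody's lemma shows that the iterates of $\Phi$ form a normal family on $U$. Choose integers $m_j\to\infty$ with $m_{j+1}-m_j\to\infty$ such that
\[
\Phi^{m_j}\to\Psi,\qquad\Phi^{m_{j+1}-m_j}\to\Xi
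\]
locally uniformly on $U$. Both limits take values in $A$, and $\Xi\circ\Psi=\Psi$. Since $A$ is compact and $\Phi(A)=A$, we have $\Psi(A)=A$. It follows that $A$ is exactly the fixed point set of $\Xi$, so it is a compact analytic set. It is therefore algebraic, and it is either finite or contains an algebraic curve.
\end{proof}

\end{document}
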